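\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title{Infinitesimal invertibility\\ of the metric inducing operators\\
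in the whole underdetermined range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove Gromov's conjecture that, for $q>n(n+1)/2$, the metric inducing operator is
  infinitesimally invertible, and hence open, over an open dense set of smooth maps
  $M^n\to\R^q$. For smaller $q$ no infinitesimal inverse exists.
\end{abstract}

\section{Introduction, main result and notations.}

Let $M$ be a smooth manifold of dimension $n\geq1$, $e_q$ the Euclidean metric of $\R^q$ and
$\Gamma^\infty(S^0_2M)$ the space of smooth symmetric $(0,2)$ tensor fields on $M$. The
{\em metric inducing operator} is
$$
\cD_{M,q}:C^\infty(M,\R^q)\to\Gamma^\infty(S^0_2M),\qquad \cD_{M,q}(f)=f^*e_q .
$$
The system $\cD_{M,q}(f)=g$ has $s_n=n(n+1)/2$ equations and $q$ unknowns, so it is
underdetermined exactly when $q>s_n$. The {\em 2-rank} of $f$ at a point is the dimension of
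the span of its first and second partial derivatives there. The map $f$ is {\em free} if its
2-rank is $n+s_n$ everywhere, and it has {\em full 2-rank} if its 2-rank is $\min\{q,n+s_n\}$
everywhere.

Nash~\cite{Nas56} found that, at a free map, the linearization of $\cD_{M,q}$ has a right
inverse which is a Partial Differential Operator (PDO). This property, called
{\em infinitesimal invertibility}, implies that $\cD_{M,q}$ is open over the free maps
(\cite{Gro86}, Sec.~2.3.2). Free maps are dense when $q\geq s_n+2n$ and do not exist when
$q<s_n+n$. Gromov conjectured that it is enough for the system to be underdetermined
(\cite{Gro17}; we follow the formulation in~\cite{DeL17}):

\begin{conjecture*}
  For every $q>s_n$ there is an open dense subset of $C^\infty(M,\R^q)$ on which $\cD_{M,q}$
  is an open map.
\end{conjecture*}

D'Ambra and Loi~\cite{DL07} proved openness over a non-empty open set of maps $\R^2\to\R^4$,
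and De Leo~\cite{DeL10} did so for maps $\R^n\to\R^{n+s_n-1}$. The closest result to ours is
in~\cite{DeL17}. There, carrying out a suggestion of~\cite{Gro86}, Sec.~2.3.8~(E), De Leo
obtains infinitesimal invertibility for
$$
q\geq n+s_n-\sqrt{n/2}+1/2
$$
over an open dense subset of the maps of full 2-rank. The latter restriction cannot be removed
by general position: for $s_n<q<s_n+2n$, the jets whose 2-rank is not full have codimension
$|q-n-s_n|+1\leq n$. In~\cite{Gro22}, Sec.~3, Gromov discusses some maps whose 2-rank drops
and suggests, without proof, that generic immersions are infinitesimally invertible for
$q\geq s_n+n$. For surfaces in $\R^4$, Kohlmeier~\cite{Koh26} recently gave an explicit second
order right inverse on the region where certain invariants of the surface do not vanish.

In this article we prove the conjecture in full, and we show that its bound is the exact
threshold for infinitesimal invertibility (the precise statements are
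Theorems~\ref{thm:infinv}, \ref{thm:isom} and~\ref{thm:sharp} and Corollary~\ref{cor:open} in
Sec.~\ref{sec:mr}):

\begin{theorem*}
  For every $n$-manifold $M$ and every $q>s_n$, the operator $\cD_{M,q}$ is infinitesimally
  invertible, and therefore open, over an open dense subset of $C^\infty(M,\R^q)$. For
  $q\leq s_n$, it is not infinitesimally invertible over any non-empty set of maps.
\end{theorem*}

In Sec.~\ref{sec:curved} we extend the first statement to real analytic curved targets.

Two ideas of the proof come from Gromov's theorem on generic underdetermined linear PDOs
(\cite{Gro86}, Sec.~2.3.8; see also~\cite{DeL17}). One looks for a left inverse of the adjoint
operator, which is an algebraic problem, and one uses the fact that the singularities of the
inverse can be removed unless they lie along a characteristic submanifold. That theorem does
not apply here, because the coefficients of our operator are derivatives of a single map and
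so are far from generic. Instead of reducing to an operator with independent coefficients,
as in~\cite{DeL17}, we study the ideal $I$ of all denominators of left inverses, in the ring of
polynomials in the jets of $f$. A count of transcendence degrees shows that $I\neq0$
(Sec.~\ref{sec:generic}). We then show that, along a component of finite codimension of the zero
set of $I$, {\em every} covector must be characteristic, and that this can only happen in
codimension larger than $n$ (Secs.~\ref{sec:char} and~\ref{sec:height}).

Manifolds are second countable and without boundary, and function spaces carry the strong
Whitney topology. The indices $\alpha,\beta,\gamma$ run from 1 to $n$, the indices $i,j,l$ run
from 1 to $q$, and they are summed when repeated. Multi-indices are denoted by
$A,B\in{\mathbb N}^n$, and $A\alpha$ is obtained from $A$ by adding 1 to its $\alpha$-th entry.
We set
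$$
c=n+q-s_n,
$$
so that $q>s_n$ means $c>n$. We assume $q>s_n$ in Secs.~\ref{sec:generic}--\ref{sec:height}.

\section{The stress PDO $\cS_f$}
\label{sec:stress}

The linearization of $\cD_{M,q}$ at $f$ is the first order linear PDO $L_f$ that sends a map
$u:M\to\R^q$ to the tensor
\begin{equation}
  \label{eq:lin}
  (L_fu)_{\alpha\beta}=\partial_\alpha f\cdot\partial_\beta u+\partial_\beta f\cdot\partial_\alpha u .
\end{equation}

\begin{definition}
  \label{def:infinv}
  Let $\cA$ be the set of $C^d$ maps whose $d$-jets lie in a given open subset of
  $J^d(M,\R^q)$, and let $\cA^\infty=\cA\cap C^\infty(M,\R^q)$. An {\em infinitesimal inverse}
  of $\cD_{M,q}$ over $\cA$, of {\em order} $s$ and {\em defect} $d\geq1$, is a family of linear
  PDOs $\cE_f$, $f\in\cA$, of order at most $s$, whose coefficients are smooth functions of
  $j^df$ and such that $L_f(\cE_fg)=g$ whenever $f\in\cA$ is $C^{d+1}$ and $g$ is a $C^{s+1}$
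  symmetric $(0,2)$ tensor field.
\end{definition}

The only analytic tool that we need is the Nash--Gromov Implicit Function Theorem
(\cite{Gro86}, Sec.~2.3.2). It holds for all smooth PDOs from sections of a fibration to sections
of a vector bundle, and for our first order operator it reads as follows.

\begin{theorem}[Gromov, 1986]
  \label{thm:IFT}
  Suppose that $\cD_{M,q}$ has an infinitesimal inverse of order $s$ and defect $d$ over $\cA$,
  and set $\bar s=\max\{d,s+2\}$. Then:
  \begin{enumerate}
  \item the restriction of $\cD_{M,q}$ to $\cA^\infty$ is an open map;
  \item for each $f_0\in\cA^\infty$ there is a $C^{\bar s+s+1}$-neighborhood $U$ of zero such that
    $\cD_{M,q}(f)=\cD_{M,q}(f_0)+g$ has a $C^\ell$ solution whenever $\ell\geq\bar s+1$ and
    $g\in U$ is of class $C^{\ell+s}$.
  \end{enumerate}
\end{theorem}

Let $|\Lambda|$ be the line bundle of densities on $M$. We call {\em stress} a section
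$\sigma=(\sigma^{\alpha\beta})$ of $S^2TM\otimes|\Lambda|$. If $u$ has compact support, an
integration by parts gives
$$
\int_M\sigma^{\alpha\beta}(L_fu)_{\alpha\beta}=-2\int_M u\cdot\cS_f\sigma,
$$
where
\begin{equation}
  \label{eq:stress}
  \cS_f\sigma=\partial_\beta\left(\sigma^{\alpha\beta}\partial_\alpha f\right)
  =\sigma^{\alpha\beta}\,\partial^2_{\alpha\beta}f+(\partial_\beta\sigma^{\alpha\beta})\,\partial_\alpha f .
\end{equation}
Thus $-2\cS_f$ is the formal adjoint $\overline{L_f}$ of $L_f$. In particular the
{\em stress PDO} $\cS_f$, which takes values in the sections of $\R^q\otimes|\Lambda|$, does not
depend on the coordinates.

\begin{definition}
  \label{def:H}
  Let $k\geq s+2$ and let $\Omega\subset J^k(M,\R^q)$ be open. An {\em $\Omega$-universal left
  inverse} of order $s$ is a family of linear maps
  $$
  \cM(j^k_xf):J^s_x(\R^q\otimes|\Lambda|)\to(S^2TM\otimes|\Lambda|)_x,
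  $$
  depending smoothly on $j^k_xf\in\Omega$, such that
  \begin{equation}
    \label{eq:MS}
    \cM(j^k_xf)\left(j^s_x(\cS_f\sigma)\right)=\sigma(x)
  \end{equation}
  for all smooth germs $f,\sigma$ at $x$ with $j^k_xf\in\Omega$. We denote by $\cH^{k,s}$ the
  union of all open sets $\Omega$ that admit such an inverse.
\end{definition}

The set $\cH^{k,s}$ is open and, by its definition, invariant under local diffeomorphisms of $M$.

\begin{lemma}
  \label{lem:patch}
  Let $d=k+s$. Then $\cD_{M,q}$ has an infinitesimal inverse of order $s$ and defect $d$ over
  the set of $C^d$ maps $f$ such that $j^kf(M)\subset\cH^{k,s}$.
\end{lemma}
\begin{proof}
  Condition~(\ref{eq:MS}) is preserved by pointwise convex combinations. A partition of unity on
  the manifold $\cH^{k,s}$ therefore gives a $\cH^{k,s}$-universal left inverse $\cM$. If $f$ is
  smooth on an open subset of $M$ and its $k$-jets lie in $\cH^{k,s}$, then $\cM_f=\cM(j^kf)$ is
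  a linear PDO of order at most $s$ and $\cM_f\cS_f$ is the identity. Taking formal adjoints, we
  see that $\cE_f=-\frac12\overline{\cM_f}$ is a right inverse of $L_f$. Its coefficients involve
  at most $s$ derivatives of those of $\cM_f$, so they are smooth functions of $j^df$. The
  identity $L_f(\cE_fg)=g$ at a point involves only $j^{d+1}f$ and $j^{s+1}g$ at that point, so it
  holds under the regularity assumptions of Definition~\ref{def:infinv}.
\end{proof}

\begin{example}
  If $\cS_f\sigma=0$ near $x$ and $\sigma(x)\neq0$, then the jets of $f$ at $x$ belong to no
  $\cH^{k,s}$. This happens for every minimal immersion, with
  $\sigma^{\alpha\beta}=\sqrt{\det g}\,g^{\alpha\beta}$ and $g=f^*e_q$. It also happens for the
  torus $(\cos x^1,\sin x^1,\cos x^2,\sin x^2)$ in $\R^4$, with $\sigma^{12}=1$ and
  $\sigma^{11}=\sigma^{22}=0$. So a genericity assumption is needed even among maps of full 2-rank.
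\end{example}

The next three sections show that the complement of $\cH^{k,s}$ has codimension at least $c$
for suitable $k$ and $s$.

\section{Left invertibility at generic jets}
\label{sec:generic}

We work in a chart of $M$ and replace the derivatives $\partial_Af^i$ and
$\partial_A\sigma^{\alpha\beta}$ by independent symbols. Set
$$
R_0=\R,\qquad R_k=R_0\left[\,y^i_A:1\leq|A|\leq k\,\right],\qquad R=\bigcup_kR_k,
$$
and write $y_A$ for the vector $(y^1_A,\dots,y^q_A)$. Let $F$ be the free $R$-module on the
symbols $\sigma^{\alpha\beta}_A=\sigma^{\beta\alpha}_A$, $|A|\geq0$, where we omit $A$ if $A=0$. The
total derivatives $D_\gamma$ act on $R$ and on $F$ by
$$
D_\gamma y^i_A=y^i_{A\gamma},\qquad D_\gamma\sigma^{\alpha\beta}_A=\sigma^{\alpha\beta}_{A\gamma}
$$
and the Leibniz rule. We denote their compositions by $D_A$ and, for $p\in R$, we set
$Dp=(D_1p,\dots,D_np)$. The stress PDO is represented by $S=(S^1,\dots,S^q)$, where
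\begin{equation}
  \label{eq:S}
  S^i=y^i_{\alpha\beta}\,\sigma^{\alpha\beta}+y^i_\alpha\,\sigma^{\alpha\beta}_\beta\in F .
\end{equation}
Let $N\subset F$ be the $R$-submodule generated by all the $D_AS^i$. Note that $D_\gamma N\subset N$.

\begin{definition}
  The {\em ideal of denominators} is
  $$
  I=\{p\in R:\ p\,\sigma^{\alpha\beta}\in N\ \hbox{ for all }\alpha,\beta\}.
  $$
  We set $I_k=I\cap R_k$.
\end{definition}

Explicitly, $p\in I$ when, for some $s$, there are $\mu^{\alpha\beta A}_i\in R$ such that
\begin{equation}
  \label{eq:denominator}
  p\,\sigma^{\alpha\beta}=\sum_{|A|\leq s}\mu^{\alpha\beta A}_i\,D_AS^i\qquad\hbox{for all }\alpha,\beta .
\end{equation}
Substituting the derivatives of a map and of a stress for the symbols, we see that the
$\mu^{\alpha\beta A}_i/p$ are the coefficients of a universal left inverse over $\{p\neq0\}$.

The first step is to find one non-zero denominator. The idea is to read $\cS_f\sigma=0$ as a
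system for $f$. A given $\sigma$ imposes one equation on each of the $q$ components of $f$, while
$\sigma$ itself has only $s_n<q$ components.

\begin{proposition}
  \label{prop:nonzero}
  $I\neq0$.
\end{proposition}
\begin{proof}
  Choose $s$ so that $(q-s_n)(s+1)>ns_n$ or, equivalently,
  \begin{equation}
    \label{eq:count}
    q\binom{n+s}{n}>s_n\binom{n+s+1}{n}.
  \end{equation}
  Let $\bK$ and $\bK_k$ be the fraction fields of $R$ and $R_k$. We claim that each
  $\sigma^{\alpha\beta}$ is a $\bK$-linear combination, in $\bK\otimes_RF$, of the $D_AS^i$ with
  $|A|\leq s$. The proposition follows from this by clearing denominators.

  If the claim is false, there is a $\bK$-linear map $\tau:\bK\otimes_RF\to\bK$ that vanishes on
  these $D_AS^i$ but not on all the $\sigma^{\alpha\beta}$. Set
  $\tau^{\alpha\beta}_B=\tau(\sigma^{\alpha\beta}_B)$ and let $\bL_k\subset\bK$ be the field
  generated over $\bK_k$ by the $\tau^{\alpha\beta}_B$ with $|B|\leq s+1$. Counting generators,
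  \begin{equation}
    \label{eq:tr1}
    \trdeg(\bL_1/\bK_1)\leq s_n\binom{n+s+1}{n}.
  \end{equation}

  Fix $0\leq m\leq s$ and let $\nu_m$ be the number of multi-indices of length $m$. If $|A|=m$,
  then $D_AS^i-y^i_{A\alpha\beta}\sigma^{\alpha\beta}$ is a combination of the
  $\sigma^{\alpha\beta}_B$, $|B|\leq m+1$, with coefficients in $R_{m+1}$. Applying $\tau$, we get
  \begin{equation}
    \label{eq:top}
    \tau^{\alpha\beta}\,y^i_{A\alpha\beta}\in\bL_{m+1},\qquad |A|=m,\quad i=1,\dots,q .
  \end{equation}
  These are $q\nu_m$ linear equations, with coefficients in $\bL_{m+1}$, for the $q\nu_{m+2}$
  elements $y^i_B$, $|B|=m+2$, that generate $\bL_{m+2}$ over $\bL_{m+1}$. Their matrix has rank
  $q\nu_m$. Indeed, it has one block for each $i$, and the rows of a block are the coefficient
  vectors of the polynomials $\xi^A\cdot\tau^{\alpha\beta}\xi_\alpha\xi_\beta$, $|A|=m$. These
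  are linearly independent because $\tau^{\alpha\beta}\xi_\alpha\xi_\beta\neq0$. Hence
  \begin{equation}
    \label{eq:tr2}
    \trdeg(\bL_{m+2}/\bL_{m+1})\leq q\nu_{m+2}-q\nu_m .
  \end{equation}
  Since $\nu_0+\dots+\nu_s=\binom{n+s}{n}$, from (\ref{eq:count}), (\ref{eq:tr1})
  and~(\ref{eq:tr2}) we obtain
  $$
  \trdeg(\bL_{s+2}/\bK_1)<q(\nu_2+\dots+\nu_{s+2})=\trdeg(\bK_{s+2}/\bK_1).
  $$
  This is impossible, because $\bK_{s+2}\subset\bL_{s+2}$.
\end{proof}

We now have a left inverse outside a hypersurface of a jet space. This is not enough, since the
jets of a generic map may cross that hypersurface. The simplest case shows how further
denominators arise.

\begin{example}
  \label{ex:curves}
  For plane curves ($n=1$, $q=2$) we have $S=y''\sigma+y'\sigma'$. The polynomial $p=\det(y',y'')$
  belongs to $I$, because $\det(y',S)=p\,\sigma$. It vanishes at the inflection points, which are in
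  general stable under perturbations. However,
  $$
  (Dp)\,y'\,\sigma=y'\,D(p\,\sigma)+y''\,p\,\sigma-p\,S,
  $$
  so both components of $(Dp)\,y'$ belong to $I$ as well. The zeros of $I$ are thus contained in
  the set $\{p=Dp=0\}$, which has codimension~2.
\end{example}

\section{Characteristic covectors of the stress PDO}
\label{sec:char}

Let $\kappa$ be a field containing $\R$. By a {\em 2-jet over $\kappa$} we mean a family
$y=(y_\alpha,y_{\alpha\beta})$ of vectors of $\kappa^q$ with $y_{\alpha\beta}=y_{\beta\alpha}$. Given
$y$ and a covector $\xi\in\kappa^n$, we define a linear map from the symmetric $n\times n$
matrices to $\kappa^q\oplus\bigwedge^{n+1}\kappa^q$ by
\begin{equation}
  \label{eq:symbol}
  P(y,\xi)\,\sigma=\left(\sigma^{\alpha\beta}\xi_\beta\,y_\alpha\,,\;
  \sigma^{\alpha\beta}\,y_{\alpha\beta}\wedge y_1\wedge\dots\wedge y_n\right).
\end{equation}

\begin{definition}
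  The covector $\xi$ is {\em characteristic} for $y$ if $P(y,\xi)$ is not injective.
\end{definition}

Below, $\Delta(y,\xi)\in R_2[\xi]$ denotes any $s_n\times s_n$ minor of the matrix of $P$. Thus $\xi$
is characteristic if and only if all the $\Delta(y,\xi)$ vanish. Each row of the matrix is homogeneous
in $\xi$, of degree 1 or 0, and so each $\Delta$ is homogeneous in $\xi$.

If $v^\alpha y_\alpha=0$ for some $v\neq0$, then $v\otimes v\in\ker P(y,\xi)$ and every covector is
characteristic. If the $y_\alpha$ are linearly independent, the first component
of~(\ref{eq:symbol}) vanishes exactly when $\sigma^{\alpha\beta}\xi_\beta=0$, that is, when
$\sigma\in S^2(\ker\xi)$. Therefore, if $\xi\neq0$ and $v_1,\dots,v_{n-1}$ is a basis of $\ker\xi$,
then $\xi$ is non-characteristic if and only if the $s_n$ vectors
\begin{equation}
  \label{eq:Janet}
  y_1,\dots,y_n,\qquad v_a^\alpha v_b^\beta\,y_{\alpha\beta}\quad(1\leq a\leq b\leq n-1)
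\end{equation}
are linearly independent. This is the classical condition of Janet; the characteristic variety
of the isometric system is studied in depth in~\cite{BGY83}.

The next lemma generalizes Example~\ref{ex:curves}. It is an algebraic form of Gromov's removal
of singularities along non-characteristic submanifolds, and it is akin to the fact that the
characteristic variety of a $D$-module contains the conormals to its support.

\begin{lemma}
  \label{lem:closure}
  If $p\in\sqrt I$, then $\Delta(y,Dp)\in\sqrt I$ for every minor $\Delta$.
\end{lemma}
\begin{proof}
  We write $\equiv$ for componentwise congruence modulo $N$. Taking the wedge product of $S$ with
  $y_1\wedge\dots\wedge y_n$, we get
  \begin{equation}
    \label{eq:normal}
    \sigma^{\alpha\beta}\,y_{\alpha\beta}\wedge y_1\wedge\dots\wedge y_n\equiv0 .
  \end{equation}
  Since $N$ is stable under total derivatives, for every $u\in I$ we also have
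  \begin{equation}
    \label{eq:tangent}
    (D_\beta u)\,\sigma^{\alpha\beta}\,y_\alpha
    =y_\alpha\,D_\beta(u\,\sigma^{\alpha\beta})+y_{\alpha\beta}\,u\,\sigma^{\alpha\beta}-u\,S\equiv0 .
  \end{equation}
  Set $\delta=\Delta(y,Dp)$. We claim that, for all integers $a\geq0$ and $b\geq1$,
  \begin{equation}
    \label{eq:step}
    \delta^ap^b\in I\quad\Longrightarrow\quad\delta^{a+2}p^{b-1}\in I .
  \end{equation}
  Indeed, let $u=\delta^{a+1}p^b\in I$ and $v=\delta^{a+1}p^{b-1}$. Then
  $$
  D_\beta u=b\,v\,D_\beta p+(a+1)\,\delta^ap^b\,D_\beta\delta ,
  $$
  and the last term belongs to $I$. So (\ref{eq:tangent}) gives
  $v\,(D_\beta p)\,\sigma^{\alpha\beta}y_\alpha\equiv0$. Together with~(\ref{eq:normal}), this says
  that $v\,P(y,Dp)\,\sigma\equiv0$. Now keep the $s_n$ rows of $P$ that define $\Delta$ and multiply by
  the adjugate of the resulting square matrix. We get $v\,\delta\,\sigma^{\alpha\beta}\equiv0$ for all
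  $\alpha,\beta$, which proves~(\ref{eq:step}).

  If $p^b\in I$, then $b$ applications of~(\ref{eq:step}) give $\delta^{2b}\in I$.
\end{proof}

The lemma gives no information at the jets for which all covectors are characteristic, so we must
show that these are rare. Let $\fb\subset R_2$ be the ideal generated by the coefficients of all the
minors $\Delta$, seen as polynomials in $\xi$. Since $\kappa$ is infinite, a 2-jet over $\kappa$ is
a zero of $\fb$ if and only if every $\xi\in\kappa^n$ is characteristic for it. Recall that the height
$\hgt$ of an ideal is the least height of a prime containing it ($\infty$ for the unit ideal). For
an ideal of real polynomials it equals the codimension of the set of its complex zeros.

\begin{lemma}
  \label{lem:codim}
  $\hgt\fb\geq c$.
\end{lemma}
\begin{proof}
  Let $Y$ be the set of complex zeros of $\fb$. If $n=1$, then $Y=\{y_1=0\}$ has codimension $q=c$.
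  Let $n\geq2$. We only use the covectors $\xi=(t,-1,0,\dots,0)$, $t\in\C$. For them, the
  list~(\ref{eq:Janet}) can be taken to consist of the $s_n-n+1$ constant vectors
  \begin{equation}
    \label{eq:const}
    y_1,\dots,y_n,\qquad y_{\alpha\beta}\quad(3\leq\alpha\leq\beta\leq n)
  \end{equation}
  and of the $n-1$ vectors
  $$
  w_1(t)=y_{11}+2t\,y_{12}+t^2y_{22},\qquad
  w_{\alpha-1}(t)=y_{1\alpha}+t\,y_{2\alpha}\quad(3\leq\alpha\leq n).
  $$
  At a point of $Y$, this list is linearly dependent for every $t$.

  The jets for which the vectors~(\ref{eq:const}) are already dependent have codimension
  $q-(s_n-n+1)+1=c$. So we may fix independent values of~(\ref{eq:const}) and estimate the
  codimension of $Y$ in the space of the remaining $2n-1$ vectors. The quotient of $\C^q$ by the span
  of~(\ref{eq:const}) has dimension $m=c-1\geq n$, and we identify it with $\C^m$. Projecting the
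  remaining vectors to it, we are reduced to showing that the algebraic cone
  $$
  C=\left\{w_1(t)\wedge\dots\wedge w_{n-1}(t)=0\ \hbox{ for all }t\right\}\subset(\C^m)^{2n-1}
  $$
  has codimension at least $c$. Every irreducible component of $C$ contains the origin, so it is
  enough to find a linear subspace of dimension $c$ that meets $C$ only there.

  Make $\C[z]$ into a $\C[t]$-module by setting $t=z^m$. This module is free with basis
  $1,z,\dots,z^{m-1}$, and so it is identified with $\C[t]^m$. Polynomials of degree less than $2m$
  in $z$ correspond to vectors of degree at most 1 in $t$. Given $\varphi\in\C[z]$ of degree at most
  $m$, set
  $$
  w_a=z^{a-1}\varphi,\qquad a=1,\dots,n-1 .
  $$
  These have degree at most $m+n-2<2m$, so they define a point of $(\C^m)^{2n-1}$, with $y_{22}=0$.
  This point depends linearly and injectively on $\varphi$, and so it ranges over a subspace of
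  dimension $m+1=c$. If $\varphi\neq0$, the $w_a$ are linearly independent over $\C[t]$, because
  $1,z,\dots,z^{n-2}$ are and $\C[z]$ is a domain. Then $w_1\wedge\dots\wedge w_{n-1}\neq0$ and the
  point is not in $C$.
\end{proof}

\section{Codimension of the singular jets}
\label{sec:height}

We can now prove the main algebraic result. We use the following standard facts about a
Noetherian ring (see~\cite{Mat86}): an ideal has finitely many minimal primes, and the extension
of a prime ideal to a polynomial ring in finitely many variables is a prime of the same height.
In particular such an extension preserves the height of every ideal.

\begin{theorem}
  \label{thm:height}
  There is a $k$ such that $\hgt I_k\geq c$.
\end{theorem}
\begin{proof}
  Suppose that $\hgt I_k<c$ for all $k$.

  \medskip\noindent{\em Step 1: some component persists at all orders.}
  Let $\fq\subset R_{k+1}$ be a prime containing $I_{k+1}$ and set $\fq'=\fq\cap R_k$. Then
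  $\fq'\supset I_k$ and
  $$
  \hgt\fq\geq\hgt(\fq'R_{k+1})=\hgt\fq'\geq\hgt I_k,
  $$
  where the first inequality is strict unless $\fq=\fq'R_{k+1}$. So the sequence $\hgt I_k$ is
  non-decreasing, and it equals a constant $h<c$ for all $k$ from some $k_0\geq2$ on. For $k\geq k_0$,
  let $X_k$ be the set of ideals $\fq R$, where $\fq\subset R_k$ is a prime of height $h$ containing
  $I_k$. Such primes are minimal over $I_k$, so $X_k$ is finite. It is non-empty, and the inequalities
  above show that $X_{k+1}\subset X_k$. Hence some ideal $\fp$ belongs to all the $X_k$.

  This $\fp$ is a prime of $R$ containing $I$. Set $\fp_k=\fp\cap R_k$. For $k\geq k_0$, the ideal
  $\fp_k$ generates $\fp$, has height $h$ and is a minimal prime of $I_k$. Moreover $\fp\neq0$ by
  Proposition~\ref{prop:nonzero}, and $\fb\not\subset\fp$ by Lemma~\ref{lem:codim}.

  \medskip\noindent{\em Step 2: its conormals are characteristic.} We claim that
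  \begin{equation}
    \label{eq:conormal}
    \Delta(y,Dp)\in\fp\qquad\hbox{for all $p\in\fp$ and all minors $\Delta$}.
  \end{equation}
  Take $k\geq k_0$ with $p\in R_k$. Choose $u\in R_k\setminus\fp_k$ lying in all the other minimal primes
  of $I_k$. Then $up\in\sqrt I$, so $\Delta(y,D(up))\in\sqrt I\subset\fp$ by Lemma~\ref{lem:closure}.
  Now $D(up)$ is congruent to $u\,Dp$ modulo $\fp$, and $\Delta$ is homogeneous in $\xi$, say of degree
  $e$. Thus $u^e\Delta(y,Dp)\in\fp$, and (\ref{eq:conormal}) follows.

  \medskip\noindent{\em Step 3: choice of an equation.}
  Let $r$ be the least integer such that $\fp_r$ generates $\fp$. Since $\fp\neq0$ and $R_0=\R$, we
  have $r\geq1$. There is a $p\in\fp_r$ such that at least one of the derivatives
  $$
  p^A_i=\partial p/\partial y^i_A,\qquad|A|=r,
  $$
  is not in $\fp$. Otherwise $\fp_r$ would be stable under differentiation in the variables of
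  order $r$. Regard an element of $\fp_r$ as a polynomial in these variables, with coefficients in
  $R_{r-1}$. By Taylor's formula, each coefficient is an $R_r$-linear combination of the element and
  its derivatives, so it would lie in $\fp_{r-1}$. Then $\fp_{r-1}$ would generate $\fp$, against the
  choice of $r$.

  \medskip\noindent{\em Step 4: the conormal $Dp$ can be made non-characteristic.}
  Let $\kappa$ be the fraction field of $R_r/\fp_r$. Any choice of values in $\kappa$ for the variables
  of order larger than $r$ extends the map $R_r\to\kappa$ to a homomorphism $\phi:R\to\kappa$ that
  vanishes on $\fp$. We call such a $\phi$ an {\em evaluation}, and we write $\phi(y)$ for the 2-jet
  $(\phi(y_\alpha),\phi(y_{\alpha\beta}))$. By~(\ref{eq:conormal}),
  \begin{equation}
    \label{eq:eval}
    \hbox{$\phi(Dp)$ is characteristic for $\phi(y)$, for every evaluation $\phi$.}
  \end{equation}

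  The ring $R/\fp$ embeds in the ring of polynomials, over the infinite field $\kappa$, in the variables
  of order larger than $r$. Since $\fb\not\subset\fp$, some evaluation $\phi$ does not vanish on $\fb$.
  The non-characteristic covectors of $\phi(y)$ then form a non-empty Zariski open subset of $\kappa^n$.
  By Step~3 there is a $w\in\kappa^q$ such that the form
  $$
  \pi(\xi)=\sum_{|A|=r}\phi(p^A_i)\,w^i\,\xi^A
  $$
  is not zero. Fix a $\xi\in\kappa^n$ that is non-characteristic for $\phi(y)$ and has $\pi(\xi)\neq0$.

  For $\eta\in\kappa^n$, let $\phi_\eta$ be the evaluation that agrees with $\phi$ on all variables
  except those of order $r+1$, where
  $$
  \phi_\eta(y_B)=\phi(y_B)+\frac{d}{dt}\Big|_{t=0}(\xi+t\eta)^B\;w,\qquad|B|=r+1 .
  $$
  The covector $\xi$ is still non-characteristic for $\phi_\eta(y)$. If $r\geq2$, this is because the
  2-jet has not changed. If $r=1$, the vectors $\phi(y_\alpha)$, which are independent, have not changed,
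  and $\phi(y_{\alpha\beta})$ has changed by $(\xi_\alpha\eta_\beta+\eta_\alpha\xi_\beta)w$. An element
  $\sigma$ of $\ker P(\phi_\eta(y),\xi)$ satisfies $\sigma^{\alpha\beta}\xi_\beta=0$, so it annihilates
  this change and belongs to $\ker P(\phi(y),\xi)=0$.

  On the other hand, $D_\alpha p-\sum_{|A|=r}p^A_i\,y^i_{A\alpha}\in R_r$, and therefore
  \begin{align*}
    \phi_\eta(Dp)&=\phi(Dp)+\frac{d}{dt}\Big|_{t=0}\pi(\xi+t\eta)\,(\xi+t\eta)\\
    &=\phi(Dp)+\pi(\xi)\,\eta+d\pi_\xi(\eta)\,\xi .
  \end{align*}
  By Euler's identity $d\pi_\xi(\xi)=r\,\pi(\xi)$, so the linear map
  $\eta\mapsto\pi(\xi)\,\eta+d\pi_\xi(\eta)\,\xi$ has determinant $(r+1)\,\pi(\xi)^n\neq0$. We can thus
  choose $\eta$ so that $\phi_\eta(Dp)=\xi$. This contradicts~(\ref{eq:eval}).
\end{proof}

\section{Generic isometries}
\label{sec:mr}

We now return to maps of an arbitrary $n$-manifold $M$.

\begin{theorem}
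  \label{thm:infinv}
  Let $q>s_n$. There are integers $s\geq0$ and $k\geq s+2$, depending only on $n$ and $q$, with the
  following properties. Set $d=k+s$ and let $\cA$ be the set of $C^d$ maps $f:M\to\R^q$ such that
  $j^kf(M)\subset\cH^{k,s}$. Then:
  \begin{enumerate}
  \item the complement of $\cH^{k,s}$ in $J^k(M,\R^q)$ is contained in a countable union of submanifolds
    of codimension at least $n+q-s_n$;
  \item $\cD_{M,q}$ has an infinitesimal inverse of order $s$ and defect $d$ over $\cA$;
  \item $\cA^\infty$ consists of immersions and is open and dense in $C^\infty(M,\R^q)$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Take $k$ as in Theorem~\ref{thm:height} and let $p_1,\dots,p_m$ generate $I_k$. Each of them satisfies
  identities of the form~(\ref{eq:denominator}), and we can use the same $s$ for all. Increase $k$ so that
  $k\geq s+2$ and all the coefficients of these identities lie in $R_k$. The ideal generated by
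  $p_1,\dots,p_m$ in $R_k$ still has height at least $c$. None of these choices involves $M$.

  Over any chart of $M$, each set $\{p_a\neq0\}$ admits a universal left inverse of order $s$, and so it is
  contained in $\cH^{k,s}$. The complement of $\cH^{k,s}$ over the chart is thus contained in
  $\{p_1=\dots=p_m=0\}$. This is the product of the chart and a real algebraic set of codimension at
  least $c$, and so it is a finite union of submanifolds of codimension at least $c$ (see~\cite{Whi57}).
  A countable atlas gives~(1).

  Point~(2) is Lemma~\ref{lem:patch}. If $df_x(v)=0$, then $(L_fu)(v,v)=0$ for all $u$ by~(\ref{eq:lin}),
  so $L_f$ can be surjective only if $f$ is an immersion. The set $\cA^\infty$ is open because
  $\cH^{k,s}$ is. By Thom's transversality theorem (\cite{GG73}, Ch.~II, Secs.~3--4), the maps $f$ such
  that $j^kf$ is transversal to all the submanifolds in~(1) form a residual, and hence dense, subset of
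  $C^\infty(M,\R^q)$. Since $c>n$, for such $f$ the image of $j^kf$ misses these submanifolds, and so
  $f\in\cA^\infty$.
\end{proof}

Combining this with Theorem~\ref{thm:IFT}, where now $\bar s=d$, we obtain the next two statements.
The second one contains Gromov's conjecture.

\begin{theorem}
  \label{thm:isom}
  Let $q>s_n$, $f_0\in\cA^\infty$ and $g_0=\cD_{M,q}(f_0)$. Then $g_0$ has a $C^{d+s+1}$-neighborhood
  in which, for every $\ell\geq d+1$, each metric of class $C^{\ell+s}$ is induced by a $C^\ell$ immersion
  $M\to\R^q$.
\end{theorem}

\begin{corollary}
  \label{cor:open}
  For $q>s_n$, the restriction of $\cD_{M,q}$ to the open dense set $\cA^\infty\subset C^\infty(M,\R^q)$
  is an open map. In particular, the set of metrics induced by smooth immersions $M\to\R^{s_n+1}$ has a
  non-empty interior, which is dense in it.
\end{corollary}

For the last claim, note that $\cD_{M,q}(\cA^\infty)$ is open and that, by continuity, it is dense in the
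image of $\cD_{M,q}$.

It remains to prove the second half of the main theorem. That a statement of this kind should hold was
anticipated by Gromov in~\cite{Gro22}, 1.C.

\begin{theorem}
  \label{thm:sharp}
  Let $q\leq s_n$ and let $f$ be any smooth map from a non-empty open subset of $M$ to $\R^q$. Then no
  linear PDO with smooth coefficients is a right inverse of $L_f$. Hence $\cD_{M,q}$ has no infinitesimal
  inverse over any non-empty $\cA$.
\end{theorem}
\begin{proof}
  Suppose that such a right inverse exists. Fix coordinates centered at a point and let $Q$ be the ring of
  linear PDOs with coefficients in $\R[[x^1,\dots,x^n]]$. It is left and right Noetherian, because the
  graded ring of its filtration by order is a polynomial ring in $n$ variables over $\R[[x^1,\dots,x^n]]$.

  Replacing coefficients by their Taylor series, we turn $L_f$ and its right inverse into matrices $L$ and
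  $E$ over $Q$ with $LE=1$. After adding $s_n-q$ zero columns to $L$ and as many zero rows to $E$, both are
  square. Multiplication by $L$ is then a surjective endomorphism of the Noetherian right module $Q^{s_n}$,
  and so it is injective. From $L(EL-1)=0$ we get $EL=1$. This is absurd since, by~(\ref{eq:lin}), the
  operator $L$ annihilates the constant vectors.

  For the last claim, a non-empty $\cA$ is open in the $C^d$ topology. So it contains a smooth map $f$, and
  $\cE_f$ would have smooth coefficients.
\end{proof}

\begin{remark}
  For $q<s_n$ openness itself fails everywhere, by a classical count (see~\cite{GR70}). For large $k$ we
  have $q\binom{n+k+1}{n}<s_n\binom{n+k}{n}$, so the $k$-jets at a point of the induced metrics form a set of
  measure zero and the image of $\cD_{M,q}$ has empty interior. For $q=s_n$ and $n\leq2$ the conclusion of
  the conjecture fails too. In these cases immersions are not dense, because non-degenerate critical points
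  and Whitney umbrellas are stable, and $\cD_{M,q}$ is not open at a map whose induced form is somewhere
  degenerate. For $q=s_n$ and $n\geq3$, Theorem~\ref{thm:sharp} excludes an infinitesimal inverse, but we do
  not know whether generic openness can hold for other reasons.
\end{remark}

\begin{remark}
  The proof of Proposition~\ref{prop:nonzero} gives an inverse of order $\lfloor ns_n/(q-s_n)\rfloor$ outside
  a hypersurface of the jet space. The proof of Theorem~\ref{thm:height} is by contradiction, and we do not
  obtain explicit values for $s$ and $d$ in Theorem~\ref{thm:infinv}.
\end{remark}

\section{Isometries into analytic manifolds}
\label{sec:curved}

We end by replacing $\R^q$ with a real analytic pseudo-Riemannian manifold $(W,g_W)$ of dimension $q$. The
manifold $M$ and the maps are still only assumed to be smooth.

\begin{theorem}
  \label{thm:curved}
  Let $q>s_n$ and let $W_0\subset W$ be open and relatively compact. Then Theorem~\ref{thm:infinv} holds for
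  the operator $f\mapsto f^*g_W$ on maps $M\to W_0$, with $k$ and $s$ depending on $n$ and $(W_0,g_W)$. In
  particular, if $M$ or $W$ is compact, this operator is open over an open dense subset of $C^\infty(M,W)$.
\end{theorem}
\begin{proof}
  The linearization at $f$ sends a section $u$ of $f^*TW$ to
  $g_W(\partial_\alpha f,\nabla_\beta u)+g_W(\partial_\beta f,\nabla_\alpha u)$. Identifying $f^*TW$ with its
  dual through $g_W$, its adjoint is $-2\cS_f$, where
  $$
  (\cS_f\sigma)^i=\partial_\beta\left(\sigma^{\alpha\beta}\partial_\alpha f^i\right)
  +\Gamma^i_{jl}(f)\,\sigma^{\alpha\beta}\,\partial_\alpha f^j\,\partial_\beta f^l .
  $$
  Definition~\ref{def:H} and Lemma~\ref{lem:patch} carry over, with $f^*TW$ in place of the trivial bundle.

  Fix analytic coordinates $y^i$ centered at a point of $W$. We now take as $R_0$ the ring of convergent power
  series in the $y^i$, which is a Noetherian domain, and we set $D_\alpha p=y^i_\alpha\,\partial p/\partial y^i$
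  for $p\in R_0$. In (\ref{eq:S}), in~(\ref{eq:symbol}) and in the 2-jets $\phi(y)$ we replace
  $y^i_{\alpha\beta}$ by
  $$
  \tilde y^i_{\alpha\beta}=y^i_{\alpha\beta}+\Gamma^i_{jl}\,y^j_\alpha\,y^l_\beta .
  $$
  We check that Theorem~\ref{thm:height} still holds.

  It is still true that $D_AS^i-y^i_{A\alpha\beta}\sigma^{\alpha\beta}$ is a combination of the
  $\sigma^{\alpha\beta}_B$, $|B|\leq|A|+1$, with coefficients in $R_{|A|+1}$. This is the only property of $S$
  used in Proposition~\ref{prop:nonzero}. Identities~(\ref{eq:normal}) and~(\ref{eq:tangent}) hold with
  $\tilde y_{\alpha\beta}$ in place of $y_{\alpha\beta}$, and Lemma~\ref{lem:closure} follows from them. The
  new ideal $\fb$ is the extension of the old one from $\R[y^i_\alpha,\tilde y^i_{\alpha\beta}]$ to
  $R_2=R_0\otimes_\R\R[y^i_\alpha,\tilde y^i_{\alpha\beta}]$. A flat extension does not decrease heights, by
  the going-down theorem, so $\hgt\fb\geq c$.

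  The proof of Theorem~\ref{thm:height} now applies unchanged, except that in Step~3 we may have $r=0$. In that
  case, let $p$ be a non-zero element of $\fp_0$ with the least order of vanishing at the origin. Since $p$ is
  not a unit, some $\partial p/\partial y^i$ is non-zero and has smaller order, so it is not in $\fp_0$. Let
  $\kappa$ be the fraction field of $R_0/\fp_0$. Choose independent vectors $y_\alpha\in\kappa^q$ such that the
  covector $\xi_\alpha=y^i_\alpha\,\partial p/\partial y^i$ is not zero. Since $q\geq s_n$, we can then choose the
  $\tilde y_{\alpha\beta}\in\kappa^q$ so that the vectors~(\ref{eq:Janet}) are independent. This gives an
  evaluation for which $Dp$ is non-characteristic, contradicting~(\ref{eq:conormal}).

  As in the proof of Theorem~\ref{thm:infinv}, we get $k$, $s$ and $p_1,\dots,p_m\in R_k$, generating an ideal
  of height at least $c$, with the following property. Over a chart $\R^n$ of $M$ and a neighborhood $U$ of the
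  chosen point of $W$, on which the finitely many series involved converge, the complement $\Sigma$ of
  $\cH^{k,s}$ is contained in $\R^n\times Z$, where $Z=\{p_1=\dots=p_m=0\}$.

  The ring of convergent power series in all the variables $y^i,y^i_A$, $|A|\leq k$, is flat over $R_k$, because
  it has the same completion as the localization of $R_k$ at the origin. So the $p_a$ generate in it an ideal of
  height at least $c$. Hence, in a neighborhood $U'\times V$ of the origin, the analytic set $Z$ has codimension
  at least $c$ and is a countable union of submanifolds of codimension at least $c$ (see~\cite{Nar66}). Being
  invariant under translations and dilations of $\R^n$, the set $\Sigma$ is invariant under the maps
  $y_A\mapsto\lambda^{-|A|}y_A$, $\lambda=1,2,\dots$, and every jet over $U'$ is sent into $U'\times V$ by one of
  them. Thus point~(1) of Theorem~\ref{thm:infinv} holds over $U'$.

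  This property persists when $k$ and $s$ are increased, and finitely many such $U'$ cover the closure of $W_0$.
  This proves~(1), and (2) and~(3) follow as before. The last claim follows from the Implicit Function Theorem for
  the fibration $M\times W_0\to M$. If $W$ is compact we take $W_0=W$. If $M$ is compact, we note that the open
  sets $C^\infty(M,W_0)$ cover $C^\infty(M,W)$.
\end{proof}

Analyticity is used to make $R_0$ a Noetherian domain and to control the set $Z$. Our argument does not cover
target metrics that are merely smooth.

\end{document}
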